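\documentclass[leqno,a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\walls}{\mathcal{Y}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Trop}{Trop}

\begin{document}
\title[Gluing equations and the converse of Benoist's theorem]
{Gluing equations along tori and the converse of Benoist's theorem}
\author{Claude}
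\date{Autonomous unpublished manuscript}

\begin{abstract}
Benoist proved that a closed 3-manifold with an indecomposable properly convex projective
structure is made of hyperbolic pieces. Ballas, Danciger and Lee asked whether every closed
3-manifold made of hyperbolic pieces carries such a structure. We show that the answer is no.
For any orientable cusped pieces, the gluing maps which produce a convex projective manifold
have density zero, even if one may pass to covers of bounded degree. The proof combines the
isotropy of the peripheral eigenvalue variety with a length estimate for thin tori.
As an example, we treat gluings of two figure-eight knot exteriors.
\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to show that most closed 3-manifolds glued from cusped hyperbolic
pieces carry no properly convex real projective structure. Such a structure would give a solution
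of a system of gluing equations, which say that the holonomies of adjacent pieces have the same
eigenvalues on their common torus. We rule out these solutions in two steps.

In the first step, we interpret infinitesimal variations of the eigenvalues as cohomology classes
with coefficients in the sheaf of projective vector fields. The cup product on the boundary of a
piece then restricts the ways in which solutions can escape to infinity. For a generic divergent
sequence of gluing maps, it forces the eigenvalues to stay bounded and the tori to collapse.

In the second step, we show that a collapsed torus has a deep convex collar. On one of its two
sides, a curve which bounds a fixed surface becomes arbitrarily long in this collar. A counting
argument on the surface shows that this is impossible.

\subsection{Convex projective 3-manifolds}
An open set $\Omega\subset\RP^3$ is \emph{properly convex} if it is convex and bounded in some
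affine chart. We call a closed 3-manifold \emph{convex projective} if it is diffeomorphic to
$\Omega/\Gamma$, where $\Omega$ is properly convex and $\Gamma$ is a discrete group of projective
transformations acting freely on $\Omega$. Closed hyperbolic manifolds are the basic examples.

Benoist~\cite{benoist} showed that, unless the cone over $\Omega$ splits as a direct sum,
$\Omega/\Gamma$ is cut by totally geodesic tori and Klein bottles into pieces which admit complete
hyperbolic metrics of finite volume. Using reflection groups, he also gave examples in which tori
do occur. Islam and Zimmer~\cite{islam-zimmer} later extended the restriction on the pieces to
convex cocompact representations in all dimensions.

Ballas, Danciger and Lee~\cite{bdl} raised the question of the converse: \emph{is every closed
3-manifold whose JSJ decomposition has only hyperbolic pieces convex projective?} They proved
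this for the double of any cusped manifold which is infinitesimally projectively rigid relative
to its boundary. They also showed that pieces with totally geodesic boundary can be glued convexly
when their boundary geometries match. Ballas and Casella~\cite{ballas-casella} introduced gluing
equations for finding projective structures on the individual pieces. We know of no earlier
counterexample to the converse.

\begin{theorem}\label{intro:answer}
For every $d\geq1$ there are infinitely many closed orientable 3-manifolds, each glued from two
copies of the figure-eight knot exterior, which have no convex projective cover of degree at
most~$d$. In particular, the converse of Benoist's theorem is false.
\end{theorem}

\subsection{Linearized gluing equations and cup products}
Siejakowski~\cite{siejakowski} embedded the linearization
of Thurston's gluing equations into an exact sequence in the cohomology of the sheaf of Killing
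fields, and identified the derivative of a peripheral log-parameter with a cup product on the
boundary torus. We use a similar description of the variations of peripheral eigenvalues, with
projective vector fields in place of Killing fields.

This description shows that the logarithms of the peripheral eigenvalues of a piece vary in an
isotropic set. Isotropy of this kind is well known; see Neumann--Zagier~\cite{neumann-zagier},
Goldman~\cite{goldman} and Sikora~\cite{sikora}. We pass to the logarithmic limit set, as
Tillmann~\cite{tillmann} did for $SL_2\CC$. We deduce that the logarithmic eigenvalues cannot grow
without also growing along a generic system of slopes (Theorem~\ref{growth}). This is an analogue
for $SL_4$ of Hatcher's theorem on boundary slopes~\cite{hatcher}.

\subsection{Thin tori}
Bounded eigenvalues give no contradiction by themselves: the structures of~\cite{bdl} have
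peripheral eigenvalues arbitrarily close to~$1$. A finer invariant of a torus is a quadratic
form~$\beta$ on its first homology. Up to scale, it is the horosphere metric of a generalized cusp
in the sense of Ballas--Cooper--Leitner~\cite{bcl}, and it plays the role of the cusp shape.

In a hyperbolic manifold, the length of the boundary of an essential surface on an embedded cusp is
bounded in terms of the Euler characteristic of the surface \cite{agol,lackenby}. We prove a
substitute for this estimate which uses only convexity (Theorem~\ref{surface-bound}). Its proof is
modeled on Kneser's count of normal pieces and on the construction of quasimorphisms from
projections, cf.~\cite{bbf,hull-osin}.

\subsection{Generic gluings}
Nothing in the argument is special to the figure-eight knot. Fix any oriented cusped hyperbolic
3-manifolds and a pairing of their boundary tori which connects them. After choosing bases, a gluing
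is described by a tuple of integer $2\times2$ matrices of determinant~$-1$.

\begin{theorem}\label{intro:density}
Let $d\geq1$. Among the gluings whose matrices all have norm at most $R$, the proportion of those
which have a convex projective cover of degree at most $d$ tends to zero as $R\to\infty$.
\end{theorem}

Both theorems follow from the more precise Theorem~\ref{main}, which is proved in
Section~\ref{sec:proof}. Theorem~\ref{intro:density} is deduced in Section~\ref{sec:density} and
Theorem~\ref{intro:answer} in Appendix~\ref{appendix}.

\section{Projective gluing equations}
\subsection{Gluings of hyperbolic pieces}\label{sec:gluings}
A \emph{hyperbolic piece} is a compact connected oriented 3-manifold, bounded by at least one torus,
whose interior has a complete hyperbolic metric of finite volume. Let $M$ be an oriented manifold
obtained from finitely many hyperbolic pieces by identifying some pairs of boundary tori, possibly
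none. We allow $M$ to be disconnected, and we assume that it has boundary tori $T_1,\dotsc,T_n$
with $n>0$.

We choose a positively oriented basis of each $H_1(T_j;\ZZ)$. This identifies $H_1(T_j;\RR)$ with
$\RR^2$, whose standard basis we call $\mu,\ell$. We write $|\cdot|$ for Euclidean norms of vectors
and for operator norms of linear maps.

Fix a pairing $j\leftrightarrow j'$ of the boundary tori which connects the components of $M$.
A \emph{gluing} is a tuple $\varphi=(\varphi_1,\dotsc,\varphi_n)$ of matrices in $GL_2\ZZ$ of
determinant $-1$ with $\varphi_{j'}=\varphi_j^{-1}$. Attaching $T_j$ to $T_{j'}$ by $\varphi_j$
gives a closed connected oriented manifold $N(\varphi)$.

\begin{definition}\label{def:diverge}
A sequence of gluings $\varphi^k$ \emph{diverges with slopes} $s\in\RR^n$ if, for every $j$, we have
$|\varphi_j^k|\to\infty$ and the line most contracted by $\varphi_j^k$ converges to the line spanned
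by $\mu+s_j\ell$.
\end{definition}

\begin{theorem}\label{main}
For every $d\geq1$ there is a non-zero polynomial $D\in\ZZ[t_1,\dotsc,t_n]$ with the following
property. Suppose that $\varphi^k$ diverges with slopes $s$, that every $s_j$ is irrational, and that
$D(s)\neq0$. Then for all large $k$, no cover of $N(\varphi^k)$ of degree at most $d$ is convex
projective.

Moreover, $D$ is a product of integer polynomials, each of which involves only the variables
belonging to one component of $M$.
\end{theorem}

In particular, the conclusion holds for every $d$ if the slopes on each component of $M$ are
algebraically independent over $\QQ$.

\subsection{The holonomy of a torus}\label{sec:holonomy}
Let $N=\Omega/\Gamma$ be a closed oriented convex projective manifold glued from hyperbolic pieces.
Choose one of the two open convex cones $\cone\subset\RR^4$ over $\Omega$. Since $N$ is oriented,
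$\Gamma$ lifts to a subgroup of $SL_4\RR$ preserving $\cone$. We denote the Hilbert metric of
$\Omega$ by $d_\Omega$.

A \emph{wall} is a lift to the universal cover of one of the tori along which the pieces are glued.
The stabilizer $A_Y\subset\Gamma$ of a wall $Y$ is isomorphic to $\ZZ^2$.

\begin{lemma}\label{malnormal}
If a virtually nilpotent subgroup of $\Gamma$ meets both $A_Y$ and $A_Z$ non-trivially, then $Y=Z$.
Every subgroup of finite index in $\Gamma$ has trivial center.
\end{lemma}
\begin{proof}
An element which fixes two edges of the Bass--Serre tree fixes two adjacent edges. It then lies in
two distinct cusp subgroups of a hyperbolic piece, so it is trivial. Thus $A_Y\cap A_Z=1$ for
$Y\neq Z$. It follows that $A_Y$ contains the centralizer of each of its non-trivial elements.

Now let $Q$ be a subgroup meeting $A_Y$ and $A_Z$ non-trivially, with $Y\neq Z$. Every subgroup of
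finite index in $Q$ has the same property, so its center lies in $A_Y\cap A_Z=1$. Both assertions
follow, since a non-trivial nilpotent group has non-trivial center.
\end{proof}

If $\cone$ were a direct sum of smaller cones, a subgroup of finite index in $\Gamma$ would have
infinite center \cite{vey,benoist}. Hence $\Omega$ is indecomposable and the following theorem applies.
An open triangle $S\subset\Omega$ is \emph{properly embedded} if $\partial S\subset\partial\Omega$.

\begin{theorem}[Benoist {\cite[Th\'eor\`eme~1.1]{benoist}}]\label{benoist}
Let a torsion-free discrete group $\Gamma\subset SL_4\RR$ act cocompactly on an indecomposable
properly convex open set $\Omega$. Then:
\begin{enumerate}[(i)]
\item every subgroup of $\Gamma$ isomorphic to $\ZZ^2$ preserves a properly embedded triangle;
\item distinct properly embedded triangles have disjoint closures;
\item every non-trivial segment in $\partial\Omega$ lies in the boundary of a properly embedded
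triangle.
\end{enumerate}
\end{theorem}

The next lemma is essentially known \cite{benoist,bdl}. We include a proof in order to fix
coordinates.

\begin{lemma}\label{normal-form}
Let $A$ be the stabilizer of a wall and put $V=A\otimes\RR$. There are linear forms
$\lambda_1,\dotsc,\lambda_4$ on $V$ and a basis $e_1,\dotsc,e_4$ of $\RR^4$, with coordinates
$x_1,\dotsc,x_4$, in which every $\gamma\in A$ acts as
$\diag(e^{\lambda_1(\gamma)},\dotsc,e^{\lambda_4(\gamma)})$. They can be chosen so that:
\begin{enumerate}[(i)]
\item the forms $a_i=\lambda_i-\lambda_4$, $1\leq i\leq3$, are the vertices of a triangle in $V^*$
containing $0$ in its interior;
\item $\{x_1,x_2,x_3>0,\ x_4=0\}\subset\cone\subset\{x_1,x_2,x_3>0\}$;
\item neither $e_4$ nor $-e_4$ lies in $\overline{\cone}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be a properly embedded triangle preserved by $A$, and let $e_1,e_2,e_3\in\overline{\cone}$
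represent its vertices. By Theorem~\ref{benoist},
\begin{equation}\label{segments}
\text{every segment in $\partial\Omega$ which meets $\partial S$ is contained in $\partial S$.}
\end{equation}
In logarithmic coordinates, $A$ acts on $S\cong\RR^2$ freely and properly by Euclidean isometries.
The quotient is a flat torus, so $A$ acts as a lattice of translations. Hence
$\gamma e_i=e^{\lambda_i(\gamma)}e_i$ for $i\leq3$, where $\lambda_1,\lambda_2,\lambda_3$ are affinely
independent. Let $x_4$ be a non-zero linear form vanishing on $e_1,e_2,e_3$. Then
$x_4\circ\gamma=e^{\lambda_4(\gamma)}x_4$ with $\lambda_4=-\lambda_1-\lambda_2-\lambda_3$.

Put $y=e_1+e_2+e_3$ and pick $x\in\cone$ with $x_4\neq0$. Let $\gamma\to\infty$ in $A$ along a
sequence such that $[\gamma x]$ and $[\gamma y]$ converge. The distance
$d_\Omega([\gamma x],[\gamma y])$ is constant, so the two limits coincide or span a segment in
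$\partial\Omega$. By~\eqref{segments}, both lie in $\partial S$. Therefore
$e^{\lambda_4(\gamma)}/|\gamma x|\to0$ as $\gamma\to\infty$.

For some $c>0$ we have $cy-x\in\cone$. Applying $\gamma$, and then a linear form positive on
$\overline{\cone}\setminus\{0\}$, we see that $|\gamma x|/|\gamma y|$ is bounded. It follows that
$\max_i a_i(\gamma)\to+\infty$ as $\gamma\to\infty$. Every ray in $V$ stays within bounded distance
of $A$, so $\max_i a_i>0$ on $V\setminus\{0\}$. This proves~(i). In particular the four forms
$\lambda_i$ are distinct, and there is a fourth common eigenvector $e_4$.

By (i), for each $i\leq3$ there is a $\gamma\in A$ at which $\lambda_i$ exceeds the other three
forms. For $x\in\cone$ we get $x_ie_i=\lim_m e^{-m\lambda_i(\gamma)}\gamma^mx\in\overline{\cone}$.
Thus $x_i\geq0$ on $\cone$, and (ii) follows because $\cone$ is open.

Finally, suppose that $\pm e_4\in\overline{\cone}$. The segment from $e_1$ to $\pm e_4$ lies in
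$\{x_2=0\}$, so it projects into $\partial\Omega$. This contradicts~\eqref{segments}.
\end{proof}

\begin{definition}\label{def:weights}
We call $\lambda=(\lambda_1,\dotsc,\lambda_4)\colon V\to\RR^4$ the \emph{weight} of the torus. Let
$p_1,p_2,p_3>0$ be determined by $\sum p_i=1$ and $\sum p_ia_i=0$. For $v\in V$ we set
\[
\|v\|=\max_i|a_i(v)|,\qquad
\beta(v)=\sum_{i=1}^3p_i\,a_i(v)^2,\qquad
\Phi(v)=\sum_{i=1}^3p_i\log\cosh\frac{a_i(v)}{2}.
\]
\end{definition}

The form $\lambda_4$ is the only one lying in the convex hull of the other three. Hence the norm
$\|\cdot\|$, the positive definite form $\beta$ and the even convex function $\Phi$ depend only on the
conjugacy class of the holonomy of the torus. We have $\beta(v)\leq\|v\|^2$. The inequality
$\log\cosh y\geq y^2/2-y^4/12$ gives
\begin{equation}\label{Phi-beta}
\Phi(v)\geq\beta(v)/10\qquad\text{whenever }\|v\|\leq1.
\end{equation}

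\subsection{The gluing equations}\label{sec:equations}
Suppose now that $N$ is a convex projective finite cover of $N(\varphi)$. Then $N$ is glued from a
finite cover $\widehat{M}$ of $M$. Each boundary torus $b$ of $\widehat M$ covers a torus $T_{j(b)}$,
say with degree $d_b$. The covering identifies $H_1(b;\RR)$ with $\RR^2$ and $\pi_1(b)$ with a
subgroup $A_b\subset\ZZ^2$ of index $d_b$. In these coordinates, $b$ is attached to another boundary
torus $b'$ by the matrix $\varphi_{j(b)}$.

From now on, a subscript $b$ on $\lambda$, $\|\cdot\|$, $\beta$ or $\Phi$ indicates the torus. If we
order the eigenvalues in the same way on $b$ and $b'$, we obtain the \emph{gluing equations}
\begin{equation}\label{gluing}
\lambda_b=\lambda_{b'}\circ\varphi_{j(b)},
\qquad\text{and consequently}\qquad
\beta_b=\beta_{b'}\circ\varphi_{j(b)}.
\end{equation}

\section{Cup products and the growth of weights}\label{sec:cup}
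\subsection{The eigenvalue variety}
In this section $X$ is a connected finite cover of a component of $M$, and $b$ runs over its
boundary tori. Let $\mathcal{R}$ be the affine algebraic set of tuples $(\varrho,(g_b))$, where
$\varrho\in\Hom(\pi_1(X),SL_4\CC)$, $g_b\in SL_4\CC$, and $g_b^{-1}\varrho(A_b)g_b$ is diagonal for
every $b$. The diagonal entries define a regular map
\[
\chi\colon\mathcal{R}\to\mathbb{T}=\prod_b\Hom\bigl(A_b,(\CC^*)^4\bigr).
\]
Let $E\subset\mathbb{T}$ be the Zariski closure of its image. The \emph{weight} of a point of
$\mathcal{R}$ is
\[
\lambda=\log|\chi|\in\mathfrak{a}=\bigoplus_b\Hom(\RR^2,\RR^4).
\]
By Lemma~\ref{normal-form}, a convex projective structure as in Section~\ref{sec:equations} gives
a point of $\mathcal{R}$ for each component $X$ of $\widehat M$, and its weight is $(\lambda_b)$.

\begin{theorem}\label{growth}
There is a non-zero integer polynomial $D_X$ in the variables $t_{j(b)}$ with the following
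property. Let $\lambda^k$ be weights of points of $\mathcal{R}$ with
$\Lambda_k=\max_b|\lambda^k_b|\to\infty$, and let $s\in\RR^n$. If
\[
\lambda_b^k(\mu+s_{j(b)}\ell)/\Lambda_k\to0\qquad\text{for every } b,
\]
then $D_X(s)=0$.
\end{theorem}

The proof is given in Section~\ref{sec:growth-proof}, after two lemmas.

\subsection{Infinitesimal variations of the eigenvalues}
Using the standard scalar product of $\RR^4$, define an alternating form on $\mathfrak{a}$ by
\begin{equation}\label{omega}
\omega(\lambda,\lambda')=\sum_b d_b\bigl(\lambda_b(\mu)\cdot\lambda'_b(\ell)
-\lambda_b(\ell)\cdot\lambda'_b(\mu)\bigr).
\end{equation}
The Lie algebra of $\mathbb{T}$ is $\mathfrak{a}\otimes\CC$, so $\omega$ also defines an invariant
holomorphic 2-form on $\mathbb{T}$.

\begin{lemma}\label{isotropy}
The form $\omega$ vanishes on the smooth locus of every irreducible component of $E$.
\end{lemma}
\begin{proof}
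Each component of $E$ is dominated by a component of $\mathcal{R}$. By generic smoothness, it is
enough to show that $\chi^*\omega$ vanishes at smooth points of $\mathcal{R}$.

Following Weil~\cite{weil}, a tangent vector at such a point gives the cocycle
$\dot\varrho\varrho^{-1}$ and hence a class $\zeta\in H^1(X;\mathfrak{sl}_4\CC_{\Ad\varrho})$. When
$\varrho$ is the holonomy of a projective structure, this local system is the complexified sheaf of
projective vector fields. On $A_b$ we have $\varrho=g_b\diag(\chi_b)g_b^{-1}$. Differentiating, and
writing $\alpha_b=\dot\chi_b/\chi_b$ and $h=\dot g_bg_b^{-1}$, we get
\[
\dot\varrho(\gamma)\varrho(\gamma)^{-1}
=g_b\diag\bigl(\alpha_b(\gamma)\bigr)g_b^{-1}+h-\Ad\varrho(\gamma)h,
\qquad\gamma\in A_b.
\]
Thus $\zeta|_b$ is represented by the homomorphism $g_b\diag(\alpha_b)g_b^{-1}$, whose values are
invariant under $A_b$.

Let $\zeta'$ and $\alpha'$ come from a second tangent vector. The trace form gives a cup product
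$\tr(\zeta\smile\zeta')\in H^2(X;\CC)$, and
\[
\bigl\langle\tr(\zeta\smile\zeta'),[\partial X]\bigr\rangle
=\sum_b\sum_{i=1}^4\bigl\langle\alpha_{b,i}\smile\alpha'_{b,i},[b]\bigr\rangle
=\omega(\alpha,\alpha').
\]
The left-hand side is zero because $[\partial X]=0$ in $H_2(X;\CC)$.
\end{proof}

\subsection{Passing to infinity}
We use the following theorem of Bergman~\cite{bergman} and Bieri--Groves~\cite{bieri-groves}; see
also~\cite{ekl}. Let $E_0\subset(\CC^*)^m$ be an irreducible subvariety of dimension $r$, and let
$z_1,\dotsc,z_m$ be the coordinates. Let $\Trop(E_0)\subset\RR^m$ be the set of vectors
$(-\nu(z_i))_i$, where $\nu$ is a real valuation of the field $\CC(E_0)$ which is trivial on $\CC$.
Then $\Trop(E_0)$ is a finite union of rational polyhedral cones of dimension $r$. It contains every
limit of vectors $\Lambda_k^{-1}\log|z^k|$ with $z^k\in E_0$ and $\Lambda_k\to\infty$.

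\begin{lemma}\label{tropical}
If $E_0$ is a component of $E$, then $\omega$ vanishes on the linear span $W\subset\mathfrak{a}$ of
each of these cones.
\end{lemma}
\begin{proof}
Since $W$ is rational, we may choose monomial coordinates $z_1,\dotsc,z_m$ on $\mathbb{T}$ in which
$W$ is spanned by the first $r$ coordinate vectors. Write
$\omega=\sum_{i<j}\omega_{ij}\,d\log z_i\wedge d\log z_j$. We must show that $\omega_{ij}=0$ for
$i<j\leq r$.

A generic point of the cone gives a valuation $\nu$ such that $\nu(z_1),\dotsc,\nu(z_r)$ are linearly
independent over $\QQ$ and $\nu(z_j)=0$ for $j>r$. Then $z_1,\dotsc,z_r$ is a transcendence basis of
$\CC(E_0)$. Let $\mathbb{K}$ be the field of Hahn series $\sum c_qx^q$ over $\CC$ with exponents
$q=\sum_{i\leq r}q_i\nu(z_i)$, $q_i\in\QQ$. The substitution $z_i\mapsto x^{\nu(z_i)}$ embeds
$\CC(z_1,\dotsc,z_r)$ in $\mathbb{K}$ as a valued field. Since $\mathbb{K}$ is algebraically closed,
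and all extensions of a valuation to an algebraic closure are conjugate, this extends to an embedding
of the valued field $\CC(E_0)$.

For $i\leq r$, the formula $\partial_i\sum c_qx^q=\sum q_ic_qx^q$ defines a derivation of
$\mathbb{K}$. We have $\partial_iz_j/z_j=\delta_{ij}$ for $j\leq r$. For $j>r$, the series $z_j$ is a
non-zero constant plus terms with positive exponents, so $\partial_iz_j/z_j$ has positive valuation.
Hence $\omega(\partial_i,\partial_j)$ has constant term $\omega_{ij}$ for $i<j\leq r$. This series is
zero by Lemma~\ref{isotropy}.
\end{proof}

\subsection{Proof of Theorem~\ref{growth}}\label{sec:growth-proof}
Let $W$ be one of the finitely many rational subspaces of Lemma~\ref{tropical}, and assume $W\neq0$.
Consider the linear map
\begin{equation}\label{evaluation}
W\to\bigoplus_b\RR^4,\qquad\lambda\mapsto\bigl(\lambda_b(\mu+t_{j(b)}\ell)\bigr)_b.
\end{equation}
In an integral basis of $W$, its matrix has entries in $\ZZ[t]$. We claim that it is injective over
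$\QQ(t)$.

Let $\lambda(t)$ be a polynomial with values in $W$ which lies in the kernel. Put
$w_b=\lambda_b(\ell)$, so that $\lambda_b(\mu)=-t_{j(b)}w_b$. The partial derivatives of $\lambda$ also
take values in $W$. By Lemma~\ref{tropical} and~\eqref{omega},
\[
0=\omega\Bigl(\lambda,\frac{\partial\lambda}{\partial t_j}\Bigr)
=\sum_{b:\ j(b)=j}d_b\,w_b\cdot w_b\qquad\text{for every }j.
\]
Evaluating at real $t$ shows that all $w_b$ vanish, which proves the claim.

The matrix of~\eqref{evaluation} therefore has a non-zero minor of size $\dim W$. Let $D_X$ be the
product of such minors, one for each $W$. Under the hypotheses of the theorem, a subsequence of
$\lambda^k/\Lambda_k$ converges to a non-zero vector of some $W$. This vector lies in the kernel
of~\eqref{evaluation} at $t=s$, so $D_X(s)=0$. \qed

\section{The geometry of thin tori}\label{sec:thin}
\subsection{Convex collars}\label{sec:collars}
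We return to the setting of Section~\ref{sec:holonomy}. The Margulis lemma for Hilbert geometries is
due to Cooper--Long--Tillmann~\cite{clt} and Crampon--Marquis~\cite{crampon-marquis}. It provides a
constant $\varepsilon_0>0$, independent of $\Omega\subset\RP^3$ and of the discrete group $\Gamma$,
such that the elements of $\Gamma$ moving a given point by less than $\varepsilon_0$ generate a
virtually nilpotent group. We fix $L>1$ with
\[
\frac12\log\frac{L+1}{L-1}<\varepsilon_0.
\]
A subset of $\Omega$ is \emph{thin for the wall $Y$} if each of its points is moved by less than
$\varepsilon_0$ by some non-trivial element of $A_Y$.

\begin{lemma}\label{disjoint}
Let $H_Y$ be thin for $Y$, where $Y$ runs over a set of walls. Then the sets $H_Y$ are pairwise
disjoint and form a locally finite family in $\Omega$.
\end{lemma}
\begin{proof}
Disjointness follows from the Margulis lemma and Lemma~\ref{malnormal}. Only finitely many elements
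of $\Gamma$ move some point of a given compact set by less than $\varepsilon_0$, and each non-trivial
one lies in at most one $A_Y$.
\end{proof}

Fix a wall with stabilizer $A$ and use the coordinates of Lemma~\ref{normal-form}. We write $A$
additively, as a lattice in $V$. The function $P(x)=x_1^{p_1}x_2^{p_2}x_3^{p_3}$ is concave and
homogeneous of degree one on the positive octant. Every point of $\Omega$ has a unique
representative in $\cone$ with $P=1$, namely
\[
\bigl(e^{a_1(v)},e^{a_2(v)},e^{a_3(v)},\xi\bigr),\qquad v\in V,\quad\xi\in\RR.
\]
We regard $v$ and $\xi=x_4/P$ as functions on $\Omega$. An element $\gamma\in A$ acts by
$(v,\xi)\mapsto(v+\gamma,\xi)$, and the invariant triangle is $S=\{\xi=0\}$.

\begin{definition}\label{admissible}
A number $\eta\in(0,1]$ is \emph{admissible} if:
\begin{enumerate}[(i)]
\item every vector of $V$ is congruent modulo $A$ to some $w$ with $\|w\|\leq1$ and
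$\beta(w)\leq\eta$;
\item some non-zero $\gamma\in A$ satisfies $\|\gamma\|\leq1/(4L)$ and
$\beta(\gamma)\leq\eta/(10L^2)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{collar}
If $\eta$ is admissible, there is a closed, convex, $A$-invariant thin subset $H$ of $\Omega$ which
contains $S$ and satisfies
\begin{equation}\label{bottleneck}
\Phi\bigl(v(y)-v(x)\bigr)\leq2\eta
\qquad\text{for every segment }[x,y]\subset\Omega\setminus H.
\end{equation}
The triangle $S$ itself is thin as soon as some non-zero $\gamma\in A$ has $\|\gamma\|\leq1/(4L)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{normal-form}, the cone $\cone$ is given by $-R_-<x_4<R_+$, where $R_\pm$ are finite,
positive, concave, homogeneous functions on the open octant. The quotients $r_\pm=R_\pm/P$ are
continuous $A$-periodic functions of $v$. Let $m_\pm>0$ be their minima.

Suppose that $r_+$ attains its minimum at $v_0$. A linear form which supports $R_+$ from above at the
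corresponding point also supports $m_+P$ there, so it is the differential of $m_+P$. Hence
\[
r_+(v_0+w)\leq m_+\sum_ip_ie^{a_i(w)}\leq m_+\bigl(1+\beta(w)\bigr)\qquad\text{if }\|w\|\leq1.
\]
Here we used $\sum p_ia_i=0$ and $e^a\leq1+a+a^2$ for $|a|\leq1$. The same argument applies to $r_-$.
By Definition~\ref{admissible}(i),
\begin{equation}\label{sandwich}
m_\pm\leq r_\pm\leq(1+\eta)m_\pm.
\end{equation}
We define
\[
H=\Bigl\{-\frac{m_-}{1+\eta}\leq\xi\leq\frac{m_+}{1+\eta}\Bigr\}.
\]
This set is closed in $\Omega$ and $A$-invariant, and it is convex because $P$ is concave.

A segment $[x,y]$ disjoint from $H$ lies on one side of it, say where $\xi>m_+/(1+\eta)$. Represent
its endpoints by vectors with $P=1$ and put $w=v(y)-v(x)$. Then $P(x+y)=2e^{\Phi(w)}$. By
\eqref{sandwich},
\[
\frac{m_+}{1+\eta}<\xi(x+y)<(1+\eta)m_+e^{-\Phi(w)}.
\]
Thus $\Phi(w)<2\log(1+\eta)$, which gives~\eqref{bottleneck}.

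To prove thinness, take $\gamma$ as in Definition~\ref{admissible}(ii) and put
$c_i=e^{a_i(\gamma)}-1$. Then $|c_i|\leq2|a_i(\gamma)|\leq1/(2L)$ and
$0\leq\sum p_ic_i\leq\beta(\gamma)$. For $[x]\in H$ and $|t|\leq L$, consider
\[
x(t)=\bigl((1+tc_1)x_1,\,(1+tc_2)x_2,\,(1+tc_3)x_3,\,x_4\bigr).
\]
We have $x(0)=x$ and $[x(1)]=[\gamma x]$. Since $\log(1+y)\geq y-y^2$ for $|y|\leq1/2$,
\[
\log\frac{P(x(t))}{P(x)}\geq-L\beta(\gamma)-4L^2\beta(\gamma)\geq-\frac\eta2>-\log(1+\eta).
\]
Hence $-m_-<\xi(x(t))<m_+$, so $x(t)\in\cone$ for all $|t|\leq L$. Computing the cross ratio gives
$d_\Omega([x],[\gamma x])\leq\frac12\log\frac{L+1}{L-1}<\varepsilon_0$. If $x_4=0$, then
$x(t)\in\cone$ without any assumption on $\beta(\gamma)$. This proves the last assertion.
\end{proof}

\subsection{A length estimate for boundaries of surfaces}\label{sec:surface}
Let $G$ be a group of projective automorphisms of a properly convex open set $\Omega$, and let
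$\walls$ be a $G$-set. Suppose that for each $Y\in\walls$ we are given a set $H_Y\subset\Omega$ and a
function $f_Y\colon\Omega\to\RR$ such that:
\begin{enumerate}[(a)]
\item the sets $H_Y$ are non-empty, convex, closed in $\Omega$, pairwise disjoint and locally finite;
\item for all $g\in G$ we have $H_{gY}=gH_Y$, and $f_{gY}\circ g-f_Y$ is constant;
\item $|f_Y(x)-f_Y(y)|\leq1$ whenever $[x,y]\cap H_Y=\varnothing$.
\end{enumerate}
When $gY=Y$, we denote the constant in (b) by $\tau_Y(g)$.

Let $\Sigma$ be a compact connected oriented surface other than a disc, divided into $q$ triangles
with all vertices on $\partial\Sigma$. Let $\pi_1(\Sigma)$ act on $\Omega$ and $\walls$ through a
homomorphism to $G$. Suppose that the boundary lines of the universal cover $\widetilde\Sigma$ are
labeled equivariantly by elements of $\walls$. Choose a line over each boundary circle of $\Sigma$.
Let $Z_i$ be the label of the $i$-th chosen line and $\gamma_i$ the positive generator of its
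stabilizer.

\begin{theorem}\label{surface-bound}
In this situation, $\bigl|\sum_i\tau_{Z_i}(\gamma_i)\bigr|\leq1400\,q$.
\end{theorem}

Only the fact that the bound depends on $\Sigma$ alone will matter to us.

\subsection{Proof of Theorem~\ref{surface-bound}}
We begin with three elementary facts.

\begin{lemma}\label{planar}
Let $x,y,z\in\Omega$, not necessarily in general position, and let $Y\neq Z$.
\begin{enumerate}[(i)]
\item $H_Y$ and $H_Z$ cannot both meet all three of $[x,y]$, $[y,z]$, $[z,x]$.
\item If both meet $[x,y]$ and $[x,z]$, they do so in the same order, starting from $x$.
\item If $H_Y$ meets $[x,y]$ and $[x,z]$, and $H_Z$ meets $[x,y]$ and $[y,z]$, then $H_Y$ precedes
$H_Z$ on the way from $x$ to $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in an affine chart containing $\Omega$. On the convex hull of $x,y,z$ there is an affine function
which is positive on $H_Y$ and negative on $H_Z$. If a side meets both sets, the function is positive
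at the endpoint from which $H_Y$ is reached first and negative at the other endpoint. This gives (ii).
It also gives (i), since three numbers cannot have pairwise opposite signs.

If (iii) failed, the function would be negative at $x$ and positive at $y$. It would then be positive
at $z$ because $H_Y$ meets $[x,z]$, and negative at $z$ because $H_Z$ meets $[y,z]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface-bound}]
We construct a 1-cochain on $\Sigma$ whose sum along $\partial\Sigma$ is
$\sum_i\tau_{Z_i}(\gamma_i)$, and then estimate its coboundary.

Map the vertices of $\widetilde\Sigma$ equivariantly to $\Omega$, sending the vertices on a line with
label $Y$ into $H_Y$. Each edge then determines a segment in $\Omega$, and we identify it with this
segment when speaking of intersections. By convexity, each boundary edge lies in a single $H_Y$.

\emph{Selecting the intersections.}
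A \emph{node} is a pair $(\Delta,Y)$, where $\Delta$ is a triangle of $\widetilde\Sigma$ and $H_Y$
meets a side of $\Delta$. Its \emph{type} is the set of sides which $H_Y$ meets. The node is
\emph{odd} or \emph{even} according to the size of its type. It is a \emph{corner} if $H_Y$ contains a
vertex of $\Delta$. Join $(\Delta,Y)$ to $(\Delta',Y)$ when $H_Y$ meets an edge shared by $\Delta$ and
$\Delta'$. This defines a graph with valences at most three, whose quotient by the free action of
$\pi_1(\Sigma)$ is finite. Discard all components which contain no corner. From now on, only the
remaining nodes are considered.

We count in the quotient. There are at most $3q$ corners, hence at most $3q$ components. By
Lemma~\ref{planar}(i), at most $q$ nodes have a type of size three. A node with a type of size one is
not a corner, so its side is not a boundary edge and its valence is one. In a finite connected graph
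with valences at most three, the number of univalent vertices exceeds the number of trivalent ones
by at most two. Hence there are at most $7q$ nodes with a type of size one, and
\begin{equation}\label{odd}
\text{there are at most $8q$ odd nodes modulo $\pi_1(\Sigma)$.}
\end{equation}

\emph{The cochain.}
For $Z\neq Y$ put $f_Y(Z)=\sup_{H_Z}f_Y$. By (a) and (c), this number is within $1$ of $f_Y(x)$ for
every $x\in H_Z$.

Let $e=[x,y]$ be an oriented edge and $\Delta$ a triangle containing it. List, in their order along
$e$, the labels $Y_1,\dotsc,Y_m$ of the nodes $(\Delta,Y)$ such that $H_Y$ meets $e$. The list does not
depend on $\Delta$, because we discarded whole components. Since we kept all corners, $x\in H_{Y_1}$
and $y\in H_{Y_m}$. With the convention $Y_0=x$, $Y_{m+1}=y$, define
\begin{equation}\label{cochain}
c(e)=\sum_{i=1}^m\bigl(f_{Y_i}(Y_{i+1})-f_{Y_i}(Y_{i-1})\bigr).
\end{equation}
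This changes sign when $e$ is reversed, and by (b) it descends to $\Sigma$. On a boundary edge with
label $Y$ we have $c(e)=f_Y(y)-f_Y(x)$. Therefore
\begin{equation}\label{stokes}
\sum_i\tau_{Z_i}(\gamma_i)=\sum_{\Delta\subset\Sigma}c(\partial\Delta).
\end{equation}
Write $c(\partial\Delta)=\sum_Yc(\Delta,Y)$, where $c(\Delta,Y)$ collects the terms involving $f_Y$.

\emph{Each node contributes at most $12$.}
Let $[x,y]$ be a side of $\Delta$. If it misses $H_Y$, it adds nothing to $c(\Delta,Y)$, and
$|f_Y(y)-f_Y(x)|\leq1$. Otherwise $Y=Y_i$ occurs in its list. If $i<m$, the part of the side from a
point of $H_{Y_{i+1}}$ to $y$ misses $H_Y$, so $|f_Y(Y_{i+1})-f_Y(y)|\leq2$. This inequality is trivial
for $i=m$. Likewise $|f_Y(Y_{i-1})-f_Y(x)|\leq2$. In all cases, the contribution of the side is within
$4$ of $f_Y(y)-f_Y(x)$. These differences add up to zero around $\Delta$, so $|c(\Delta,Y)|\leq12$.

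\emph{Most nodes contribute nothing.}
Call two consecutive entries in the list of a side a \emph{mixed pair} unless they are even and of the
same type. Suppose that $(\Delta,Y)$ is even, is not a corner, and belongs to no mixed pair. Let $x$ be
the common vertex of its two sides. Read both lists starting from $x$. By Lemma~\ref{planar}(ii), $Y$
has the same predecessor in both lists, and also the same successor. In $\partial\Delta$, one of the two
sides points towards $x$ and the other away from it. Hence $c(\Delta,Y)=0$.

Let $o$ be the number of odd nodes in $\Delta$. Only two even types can occur on a given side. By
Lemma~\ref{planar}(iii), all nodes of one of them precede all nodes of the other. So each side has at
most $1+2o$ mixed pairs. The number of nodes in $\Delta$ which are corners, are odd, or belong to a
mixed pair is therefore at most $3+o+6(1+2o)=9+13o$.

By~\eqref{odd}, at most $113q$ nodes contribute to~\eqref{stokes}. The total is at most
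$12\cdot113\,q\leq1400\,q$ in absolute value.
\end{proof}

\section{Non-existence of convex projective structures}\label{sec:proof}
\subsection{Collapse along an irrational slope}
We need one more elementary lemma.

\begin{lemma}\label{collapse}
Let $A\subset\ZZ^2$ have finite index and let $u\in\RR^2$ have irrational slope. Let $F_k$ be norms on
$\RR^2$ with $F_k\leq C|\cdot|$ and $F_k(u)\to0$. Given $\delta>0$, the following holds for all large
$k$. Every vector is congruent modulo $A$ to some $w$ with $F_k(w)<\delta$, and some non-zero
$\gamma\in A$ has $F_k(\gamma)<\delta$.
\end{lemma}
\begin{proof}
The line $\RR u$ is dense in the compact torus $\RR^2/A$. Hence, for large $r$, the set
\[
B=\{tu+w:\ |t|\leq r,\ |w|\leq\delta/(2C)\}
\]
maps onto this torus. For large $r$ it also contains a non-zero point of $A$, by Minkowski's theorem.
On $B$ we have $F_k\leq rF_k(u)+\delta/2$.
\end{proof}

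\subsection{Proof of Theorem~\ref{main}}
The components of $M$ have finitely many connected covers $X$ of degree at most $d$. We let $D$ be
the product of the corresponding polynomials $D_X$ of Theorem~\ref{growth}.

Let $\varphi^k$ and $s$ be as in the statement. Suppose that infinitely many $N(\varphi^k)$ have a
connected convex projective cover $\Omega_k/\Gamma_k$ of degree at most $d$. Passing to a subsequence,
we may assume that the induced cover $\widehat M$ of $M$ and the pairing $b\leftrightarrow b'$ of its
boundary tori do not depend on $k$. A superscript $k$ will refer to the $k$-th structure.

Put $K_b^k=|\varphi^k_{j(b)}|$. The matrix $\varphi^k_{j(b)}$ has determinant $-1$, so it sends some
unit vector $u_b^k$ to a vector of length $1/K_b^k$. We choose the signs so that $u_b^k$ converges to a
unit vector $u_b$ proportional to $\mu+s_{j(b)}\ell$.

\emph{Step 1: the weights are bounded.}
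Let $\Lambda_k$ be the maximum of $|\lambda_b^k|$ over all boundary tori of $\widehat M$. The gluing
equations~\eqref{gluing} give
\begin{equation}\label{small-weight}
|\lambda_b^k(u_b^k)|\leq\Lambda_k/K_b^k,
\qquad\text{and hence}\qquad
\lambda_b^k(u_b)/\Lambda_k\to0.
\end{equation}
If $\Lambda_k$ were unbounded, we could pass to a subsequence along which $\Lambda_k\to\infty$ and the
maximum is attained on a fixed component $X$ of $\widehat M$. Theorem~\ref{growth} would then give
$D_X(s)=0$, contrary to our assumption.

So $\Lambda_k$ is bounded. By~\eqref{small-weight}, there is a constant $C$ such that
\begin{equation}\label{bounded}
\|\cdot\|_b^k\leq C|\cdot|\qquad\text{and}\qquad\|u_b\|_b^k\to0\qquad\text{for every }b.
\end{equation}
Lemmas~\ref{collapse} and~\ref{collar} show that, for large $k$, the invariant triangles of all these
tori are thin.

\emph{Step 2: the form $\beta$ degenerates on one side.}
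Let $B_b^k$ be the maximum of $\beta_b^k$ on the unit circle; then $0<B_b^k\leq C^2$. Choose any pair of
tori $b,b'$. After passing to a subsequence and possibly exchanging them, we have $B_b^k\geq B_{b'}^k$
for all $k$. We fix this torus $b$ and drop it from the notation. By~\eqref{gluing},
\[
\beta^k(u^k)\leq B^k/(K^k)^2.
\]
It follows that $\beta^k/B^k$ converges to the quadratic form $v\mapsto\det(u,v)^2$.

Apply Lemma~\ref{collapse} to the norms $\|\cdot\|^k+(\beta^k/B^k)^{1/2}$, using~\eqref{bounded}. We
find that for each fixed $\varepsilon\in(0,C^{-2}]$,
\begin{equation}\label{eta}
\text{the number $\eta_k=\varepsilon B^k$ is admissible for $b$ when $k$ is large.}
\end{equation}

\emph{Step 3: a fixed surface.}
Let $X$ be the component of $\widehat M$ containing $b$. The kernel of
$H_1(\partial X;\QQ)\to H_1(X;\QQ)$ is Lagrangian. Its projection to $H_1(b;\QQ)$ is non-zero, since
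otherwise the kernel would be orthogonal to $H_1(b;\QQ)$ and would therefore contain this symplectic
subspace.

Consequently there are non-trivial loops on some of the boundary tori of $X$, at most one on each and
including a loop $\gamma\in A_b$, whose sum is zero in $H_1(X;\ZZ)$. They bound a map of a compact
connected oriented surface $\Sigma$ into $X$. The tori are incompressible, so $\Sigma$ is not a disc.
Divide $\Sigma$ into $q$ triangles with all vertices on $\partial\Sigma$. These choices do not depend
on $k$.

\emph{Step 4: the boundary of the surface is too long.}
Since $u$ has irrational slope, $\kappa=|\det(u,\gamma)|$ is positive. Choose $t>0$ so small that
\[
tC|\gamma|\leq1\qquad\text{and}\qquad1/t>1400\,q,
\]
and set $\varepsilon=t^2\kappa^2/40$. Note that $\varepsilon\leq C^{-2}$. Fix $k$ so large that the
triangles of Step~1 are thin, that \eqref{eta} applies, and that $\beta^k(\gamma)>\kappa^2B^k/2$. As
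$\|t\gamma\|^k\leq1$, inequality~\eqref{Phi-beta} yields
\[
\Phi^k(t\gamma)\geq\frac{t^2\beta^k(\gamma)}{10}>\frac{t^2\kappa^2B^k}{20}=2\eta_k.
\]
The set $\{\Phi^k\leq2\eta_k\}$ is a closed, convex, symmetric neighborhood of the origin which does not
contain $t\gamma$. Hence there is a linear form $\theta$ on $\RR^2$ with $|\theta|\leq1$ on this set and
$\theta(\gamma)>1/t$.

Let $G=\pi_1(X)\subset\Gamma_k$, and let $\walls$ be the set of walls bounding the lift of $X$ preserved
by $G$. The $G$-orbits in $\walls$ correspond to the boundary tori of $X$. Choose one wall $Y$ in each
orbit. If $Y$ lies over $b$, let $H_Y$ be the collar given by Lemma~\ref{collar} for $\eta_k$, and put
$f_Y=\theta\circ v$. Otherwise, let $H_Y$ be the invariant triangle of $A_Y$ and put $f_Y=0$. In both
cases $A_Y$ preserves $H_Y$ and changes $f_Y$ only by constants. We may therefore transport these data
by $G$ to all of $\walls$.

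Condition (b) of Section~\ref{sec:surface} holds by construction. Condition (a) follows from
Lemma~\ref{disjoint}, and (c) follows from~\eqref{bottleneck} and the choice of $\theta$. A lift of the
map $\Sigma\to X$ labels the boundary lines of $\widetilde\Sigma$ equivariantly by walls. The boundary
circle on $b$ contributes $\theta(\gamma)$ to the sum in Theorem~\ref{surface-bound}, and the others
contribute zero. Thus
\[
1400\,q<1/t<\theta(\gamma)\leq1400\,q.
\]
This contradiction proves the theorem. \qed

\subsection{Density of convex projective gluings}\label{sec:density}
The following corollary contains Theorem~\ref{intro:density}.

\begin{corollary}\label{density}
Let $M$ be as in Section~\ref{sec:gluings} and let $d\geq1$. Among the gluings with
$\max_j|\varphi_j|\leq R$, the proportion for which $N(\varphi)$ has a convex projective cover of degree
at most $d$ tends to zero as $R\to\infty$.
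\end{corollary}
\begin{proof}
We use the equidistribution of lattice points in bisectors~\cite{gorodnik-oh}. For $g\in SL_2\ZZ$ with
$1<|g|\leq R$, consider the pair of lines most contracted by $g$ and by $g^{-1}$. As $R\to\infty$, these
pairs equidistribute in $\RP^1\times\RP^1$ with respect to the product of the angle measures.
Multiplication by $\diag(1,-1)$ gives the same statement for determinant $-1$. Hence the tuples
$\sigma(\varphi)\in(\RP^1)^n$ of lines most contracted by the $\varphi_j$ equidistribute for the
product measure.

Let $\mathcal{B}$ be the set of gluings having such a cover. For $K>1$, let $Z_K$ be the closure of
\[
\{\sigma(\varphi):\ \varphi\in\mathcal{B},\ |\varphi_j|\geq K\text{ for all }j\}.
\]
The gluings with $|\varphi_j|<K$ for some $j$ have density zero. Since $Z_K$ is closed, its measure is
therefore an upper bound for the upper density of $\mathcal{B}$.

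The sets $Z_K$ decrease with $K$. By Theorem~\ref{main}, a point of their intersection either has a
rational or infinite slope, or is a zero of $D$. The intersection thus has measure zero, and the
measure of $Z_K$ tends to zero.
\end{proof}

\begin{remark}
\begin{enumerate}[(1)]
\item Suppose that $M$ consists of two one-cusped pieces. Then $D$ excludes only finitely many slopes on
each side. If $\psi\in SL_2\ZZ$ is Anosov and $\varphi_0$ is any gluing matrix, the sequence
$\varphi_0\psi^k$ diverges. Its slopes are those of the stable line of $\psi$ and of the image under
$\varphi_0$ of the unstable line. Both are irrational, so Theorem~\ref{main} applies unless one of them
is among the excluded slopes.
\item The proof gives no explicit value of $k$ beyond which the conclusion holds. It also leaves open
whether every manifold glued from hyperbolic pieces has \emph{some} convex projective finite cover. If
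such covers exist, their degrees cannot be bounded in terms of the pieces.
\end{enumerate}
\end{remark}

\appendix
\section{Two copies of the figure-eight knot exterior}\label{appendix}
In this appendix we prove Theorem~\ref{intro:answer} with an explicit sequence of gluings. Let $M$
consist of two copies of the figure-eight knot exterior, with the meridian $\mu$ and the longitude
$\ell$ as the basis on each boundary torus. Let $a_k/b_k$ be the continued fraction convergents of
$e=2.718\dots$, and set
\[
P_k=\begin{bmatrix}a_k&a_{k-1}\\ b_k&b_{k-1}\end{bmatrix},\qquad
J=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad
\varphi_1^k=JP_kP_k^\top,\qquad
\varphi_2^k=(\varphi_1^k)^{-1}.
\]
For example, the convergents $8/3$, $11/4$ and $19/7$ give
\[
\varphi_1^k=\begin{bmatrix}27&10\\73&27\end{bmatrix},\quad
\begin{bmatrix}68&25\\185&68\end{bmatrix},\quad
\begin{bmatrix}177&65\\482&177\end{bmatrix}.
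\]

\begin{proof}[Proof of Theorem~\ref{intro:answer}]
The matrix $P_kP_k^\top$ is symmetric and positive definite with determinant one, and its norm tends to
infinity. The directions of both columns of $P_k$ converge to that of $(e,1)$. Hence the expanded
eigenline of $P_kP_k^\top$ converges to $\RR(e,1)$ and the contracted one to $\RR(1,-e)$.

Since $J$ is orthogonal, the line most contracted by $\varphi_1^k$ converges to $\RR(1,-e)$. The line
most contracted by $\varphi_2^k$ converges to $J\RR(e,1)=\RR(1,e)$. Thus $\varphi^k$ diverges with slopes
$(-e,e)$.

For any $d$, the polynomial of Theorem~\ref{main} has the form $D_1(t_1)D_2(t_2)$ with non-zero integer
polynomials $D_1,D_2$. It does not vanish at $(-e,e)$, because $e$ is transcendental. So for large $k$,
the manifold $N(\varphi^k)$ has no convex projective cover of degree at most $d$.

Finally, $H_1(N(\varphi^k);\ZZ)$ is the quotient of $\ZZ^2$ by $\ell$ and $\varphi_1^k(\ell)$. Its order
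is $b_k^2+b_{k-1}^2$, which tends to infinity. Infinitely many of these manifolds are therefore
distinct.
\end{proof}

The figure-eight knot exterior is infinitesimally projectively rigid relative to its boundary
\cite{heusener-porti}, so its double is convex projective by~\cite{bdl}. The existence of a convex
projective structure is thus not determined by the JSJ pieces: it depends on the gluing map.

\end{document}
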